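\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,booktabs,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mpsc}{\textsc{MinPSC}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Id}{Id}

\title{Subexponential Parameterized Algorithms for\\ Min-Power Symmetric Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

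\begin{abstract}
In Min-Power Symmetric Connectivity, one assigns transmission powers of least total value to $n$~sensors so that the bidirectional links form a connected network. Bentert et al.\ solve the problem in roughly $106^c n^{O(1)}$ randomized time and $c^{O(c\log c)}n^{O(1)}$ deterministic time, where $c$ is the number of components that remain to be connected. We show that the base can be brought arbitrarily close to one unless $c$ is much smaller than~$n$. For each $\eps>0$ there is a $\gamma>0$ such that instances with $n\le c^{1+\gamma}$ and weights at most~$W$ are solvable in deterministic $(1+\eps)^c(nW)^{O(1)}$ time. For $n\in O(c)$, a randomized algorithm achieves the same base with arbitrary weights. As a consequence, every instance~$I$ is solvable in randomized $(1+\eps)^n|I|^{O(1)}$ time. With no relation between $c$ and~$n$, we obtain deterministic $(2+\eps)^c n^{O(\log(1/\eps))}$ time. Whether a base below two is possible in that generality remains open.
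\end{abstract}

\section{Introduction}

Two wireless sensors can communicate if each transmits with enough power to reach the other. Keeping a network connected with the least total power leads to the following problem.

\begin{problem}[\textsc{Min-Power Symmetric Connectivity} (\mpsc)]\leavevmode

\noindent\textit{Input:} A connected simple graph $G=(V,E)$ with $n=|V|$, $m=|E|$, and weights $w\colon E\to\N$.

\noindent\textit{Goal:} Choose $F\subseteq E$ such that $(V,F)$ is connected and $\sum_{v\in V}\max\{w(e)\mid v\in e\in F\}$ is minimum.
\end{problem}

Bentert, van Bevern, Nichterlein, Niedermeier, and Smirnov~\cite{BBNNS} parameterize \mpsc{} by the number~$c$ of connected components formed by \emph{obligatory} edges (Definition~\ref{def:obl}). Their main theorem gives a randomized algorithm whose running time has the exponential factor $(36e^2/\sqrt{2\pi})^c\approx106^c$, and a deterministic one with the factor $c^{O(c\log c)}$. They also give an $O(3^nm)$-time algorithm and rule out $2^{o(n)}$ time under the Exponential Time Hypothesis (ETH).

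Two other lines of work bear on these bounds. First, \mpsc{} is easily written as a node-weighted Steiner tree problem with $c$~terminals (Lemma~\ref{lem:steiner}). The proper benchmarks are therefore the known bounds for Steiner trees: $3^cn^{O(1)}$~\cite{DW}, $(2+\eps)^cn^{O(\sqrt{\eps^{-1}\log\eps^{-1}})}$~\cite{Fuchs}, $2^cn^{O(\log c)}$~\cite{Vygen}, and $2^c(nW)^{O(1)}$ for weights at most~$W$~\cite{BHKK,Ned}. None has a base below two.

Second, preprints of Anthropic~\cite{Ant} and OpenAI~\cite{OAI} have recently refuted ETH; see also Gaspers~\cite{Gas}. Subexponential algorithms followed for \textsc{Set Cover} with small sets~\cite{KKN,CMZ} and for the traveling salesperson problem~\cite{TSP1,TSP2}. Closest to our setting, Hajiaghayi and Mittal~\cite{HM} solve weighted Steiner tree problems with weights of $n^{1-\Omega(1)}$ bits in time subexponential in the number of vertices. This does not give such a bound for \mpsc{}. Its Steiner formulation may have $\Theta(n^2)$ nodes, and its objective is not a function of the total edge weight.

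\begin{table}[t]
\centering
\caption{Results for \mpsc. Here $\eps>0$ is any small constant, $\gamma>0$ depends on~$\eps$, $W$ bounds the weights, and $|I|$ is the input length.}
\label{tab}
\smallskip
\begin{tabular}{llll}
\toprule
Instances & Running time & Type & Reference\\
\midrule
all & $(2+\eps)^c\,n^{O(\log(1/\eps))}$ & deterministic & Theorem~\ref{thm:general}\\
$n\le c^{1+\gamma}$ & $(1+\eps)^c\,(nW)^{O(1)}$ & deterministic & Theorem~\ref{thm:main}(i)\\
$n\in O(c)$ & $(1+\eps)^c\,|I|^{O(1)}$ & randomized & Theorem~\ref{thm:main}(ii)\\
all & $(1+\eps)^n\,|I|^{O(1)}$ & randomized & Corollary~\ref{cor:n}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Our contributions.}
Table~\ref{tab} lists the results. In Section~\ref{sec:general}, we give a short deterministic algorithm for all instances. It has base $2+\eps$, and the exponent of~$n$ is only logarithmic in~$1/\eps$.

Section~\ref{sec:main} contains the main result: the base drops to $1+\eps$ once $n\le c^{1+\gamma}$. For the parameter~$n$, we obtain base $1+\eps$ with no assumption on the density of the graph or the size of the weights. By the reduction in~\cite{BBNNS}, such algorithms are incompatible with ETH. Our proofs borrow an idea from its refutation, but they do not assume any statement of the recent preprints.

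\paragraph{Origin of the techniques.}
Section~\ref{sec:general} combines the logarithmic number of open branch vertices in Vygen's algorithm~\cite{Vygen} with precomputed small subtrees as in Fuchs et al.~\cite{Fuchs}. Section~\ref{sec:sparse} samples vertices of the unknown solution, as Hajiaghayi and Mittal~\cite{HM} do following Karger, Klein, and Tarjan~\cite{KKT}. Section~\ref{sec:tilings} uses the canonical subsolutions and the container lemma of Koana, Kumabe, and Nederlof~\cite{KKN}, with a rank bound in the spirit of~\cite{BCKN}.

Section~\ref{sec:count} adapts the idea of~\cite{OAI}, as outlined in~\cite[Remark~9]{Gas}, of replacing a flip of many bits by a polynomial in single flips plus a correction of low rank. The underlying interpolation is due to Alman and Williams~\cite{AW}. Chen, Mao, and Zhang~\cite{CMZ} reach a comparable range for \textsc{Set Cover}, and large weights have been handled for other problems in~\cite{TSP1,TSP2}. We prove the versions that we need, and claim no priority for the general principles in Sections~\ref{sec:count} and~\ref{sec:weights}.

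\section{Preliminaries}

\subsection{Notation and computational model}

Logarithms are binary, $[k]=\{1,\dots,k\}$, and $\max\emptyset=0$. We write $W\ge2$ for an upper bound on the weights and $|I|$ for the bit length of the instance. For real $0<x\le a$, we use the estimate $\binom{a}{\le x}\le(ea/x)^x$ for the number of subsets of~$[a]$ of size at most~$x$. For a set~$X$ of vectors, $jX$ is the set of all sums of $j$~members of~$X$, repetitions allowed.

In Section~\ref{sec:general}, additions and comparisons of weights have unit cost, as in~\cite{BBNNS}. In Section~\ref{sec:main}, we count bit operations. There, constant factors in running times may depend on fixed parameters such as~$\eps$, but the degrees of polynomial factors do not.

\subsection{Obligatory edges and connectors}

\begin{definition}[\cite{BBNNS}]\label{def:obl}
A function $\ell\colon V\to\N$ gives \emph{vertex lower bounds} if, in some optimal solution, each vertex~$v$ pays at least~$\ell(v)$. An edge $uv$ is \emph{obligatory} if $w(uv)\le\min\{\ell(u),\ell(v)\}$. These edges form the graph $G_\ell=(V,E_\ell)$, and $c$ is its number of connected components.
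\end{definition}

The function~$\ell$ is part of the input; $\ell\equiv0$ is always valid. A \emph{link} is an edge between distinct components of~$G_\ell$. A \emph{connector} is a set of links that becomes a spanning tree when these components are contracted. For $v\in e$ and a set~$T$ of links, let
\[
\inc(v,e):=\max\{0,w(e)-\ell(v)\},\qquad
\inc(v,T):=\max_{e\in T,\ v\in e}\inc(v,e),\qquad
\cost(T):=\sum_{v\in V}\inc(v,T).
\]
A connector of minimum cost is \emph{optimal}.

\begin{lemma}\label{lem:connector}
If $T$ is an optimal connector, then $E_\ell\cup T$ is an optimal solution to \mpsc.
\end{lemma}

\begin{proof}
The graph $(V,E_\ell\cup T)$ is connected, and $v$ pays at most $\ell(v)+\inc(v,T)$ in it. An optimal solution that respects~$\ell$ contains a connector~$T'$, and there $v$ pays at least $\ell(v)+\inc(v,T')$. Sum over all~$v$ and use $\cost(T)\le\cost(T')$.
\end{proof}

From now on, we assume $c\ge2$ and look for an optimal connector.

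\section{Parameterizing by the number of components in general instances}\label{sec:general}

\begin{theorem}\label{thm:general}
\mpsc{} with vertex lower bounds is solvable deterministically in $2^c\cdot n^{O(\log(2+c/\log n))}$ time. For every $0<\eps\le1/2$, this is at most $(2+\eps)^c\cdot n^{O(\log(1/\eps))}$.
\end{theorem}

We use the standard device of one node per power level (compare~\cite{ACM}). The graph~$H$ has a \emph{terminal} of weight zero for each component of~$G_\ell$. For each link~$e$ and each $v\in e$, it has a node $(v,e)$ of weight $\inc(v,e)$, adjacent to the terminal of the component of~$v$. Nodes $(u,e)$ and $(v,f)$ are adjacent if $uv$ is a link with $w(uv)\le\min\{w(e),w(f)\}$.

\begin{lemma}\label{lem:steiner}
Connectors and connected subgraphs of~$H$ containing all terminals can be converted into each other in polynomial time, without increasing the cost or node weight.
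\end{lemma}

\begin{proof}
Given a connector~$T$, take the terminals and, for each vertex~$v$ incident to~$T$, the node $(v,e)$ for a heaviest link $e\in T$ at~$v$. These nodes induce a connected subgraph of weight $\cost(T)$. Conversely, given a subgraph, take the link $uv$ for each of its edges $\{(u,e),(v,f)\}$. These links contain a connector~$T$. For each~$v$ incident to~$T$, some node $(v,f)$ of the subgraph has weight at least $\inc(v,T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Replace each edge of~$H$ by two opposite arcs, each with the weight of its head. Let $\st(x,S)$ be the least weight of an arc set in which every node of~$S$ is reachable from~$x$. The Dreyfus--Wagner recurrence~\cite{DW} computes it in $3^{|S|}n^{O(1)}$ time. By Lemma~\ref{lem:steiner}, we need a lightest arc set in which a fixed terminal~$x_0$ reaches all terminals.

Let $q:=2+c/\log n$ and $s:=\lceil c/q^2\rceil$. Since $c/q\le\log n$ and $c\le n$, both $3^s$ and $\binom c{\le s}\le(eq^2)^{c/q^2+1}$ are polynomial in~$n$. So we can compute $\st(x,S)$ for all~$x$ and all sets~$S$ of at most~$s$ terminals in polynomial time.

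A \emph{state} consists of a set of \emph{served} terminals and a stack of at most $1+\lceil\log(c/s)\rceil$ nodes. Initially, no terminal is served and the stack holds~$x_0$. A move pops the top node~$x$ and then either
\begin{itemize}
\item pushes two nodes $y,y'$, at cost $\st(x,\{y\})+\st(x,\{y'\})$, or
\item serves a set~$S$ of at most~$s$ terminals, at cost $\st(x,S)$.
\end{itemize}
Dijkstra's algorithm finds a cheapest sequence of moves serving all terminals in $2^cn^{O(\log q)}$ time. Every stacked node and every served terminal is reachable from~$x_0$ by arcs already paid for. Hence the sequence yields a feasible arc set of at most its cost.

Conversely, take an optimal arborescence. Attach a copy of each terminal to it as a leaf, and prune all other leaves. Split nodes with more than two children into copies, and suppress nodes with one child. This gives a binary tree with root~$x_0$ and $c$~leaves, whose total length under shortest-path distances is at most the optimum. Traverse it depth first, entering the child with fewer leaves first, and serve each subtree with at most~$s$ leaves in one move. By induction, a subtree with $k$~leaves needs stack height at most $1+\max\{0,\lceil\log(k/s)\rceil\}$, because its first child has at most $k/2$ leaves. Thus the algorithm finds the optimum.

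Finally, $\log q\le\log(1/\delta)+\delta q$ for all $\delta>0$, so $n^{\log q}\le n^{\log(1/\delta)+2\delta}\,2^{\delta c}$. The second bound follows by taking $\delta$ to be a small constant multiple of~$\eps$.
\end{proof}

\section{Subexponential running time for instances with many components}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\eps>0$ and $\nu_0\ge1$ be constants. There is a $\gamma=\gamma(\eps)>0$ such that \mpsc{} with vertex lower bounds is solvable
\begin{enumerate}[(i)]
\item deterministically in $(1+\eps)^c\cdot(nW)^{O(1)}$ time if $n\le c^{1+\gamma}$, and
\item with error probability at most $1/2$ in $(1+\eps)^c\cdot|I|^{O(1)}$ time if $n\le\nu_0c$.
\end{enumerate}
\end{theorem}

The randomized algorithm always returns a feasible solution, so repetition reduces its error probability exponentially.

\begin{corollary}\label{cor:n}
For each $\eps>0$, \mpsc{} is solvable in randomized $(1+\eps)^n|I|^{O(1)}$ time and in deterministic $(1+\eps)^n(nW)^{O(1)}$ time.
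\end{corollary}

\begin{proof}
Choose $\nu_0$ with $3^{1/\nu_0}\le1+\eps$. Use Theorem~\ref{thm:general} if $n>\nu_0c$ or $c^\gamma<\nu_0$, and Theorem~\ref{thm:main} otherwise.
\end{proof}

Throughout this section, $\nu:=n/c$. We assume that $\nu\le c$ and, by Theorem~\ref{thm:general}, that $c$ exceeds any constant we need.

\paragraph{Algorithm outline.}
\begin{enumerate}
\item Branch into instances with $O(c\,\nu^{9})$ links (Section~\ref{sec:sparse}).
\item Guess the powers of a few vertices, so that the cost becomes a sum over small pieces of the connector. Then branch until few candidate pieces remain (Section~\ref{sec:tilings}).
\item Find a lightest set of pieces forming a connector by evaluating a sum of determinants (Section~\ref{sec:count}). For large weights, use this evaluation within a randomized search (Section~\ref{sec:weights}).
\end{enumerate}

\subsection{Reducing the number of links}\label{sec:sparse}

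\begin{proposition}\label{prop:sparse}
For $0<\delta\le1/2$, one can list in $2^{O(\delta c)}n^{O(1)}$ time $2^{O(\delta c)}$ sets of at most $c\,(11\nu/\delta)^9$ links each, one of which contains an optimal connector.
\end{proposition}

We obtain this by iterating the following step. Each iteration makes the guesses of the next one cheaper.

\begin{lemma}\label{lem:round}
Let $\Delta\ge3$ and $L\ge1$ be integers, and let $E'$ be a set of at most $c\Delta$ links. One can list $2^{O((c/L)\log(\Delta L))}$ subsets of~$E'$, each of size at most $11c\nu^2L^2$, in time within a polynomial factor of this bound. If $E'$ contains an optimal connector, then so does one of the subsets.
\end{lemma}

\begin{proof}
Fix a total order~$\prec$ on the links by nondecreasing weight. Let $T\subseteq E'$ be an optimal connector and $X$ the set of its at most $2c$ endpoints. For $u\in X$, let $p(u)$ be the last link of~$T$ at~$u$. We say that $u\in X$ \emph{offers} a link $uv\in E'$ to~$v$ if $uv\preceq p(u)$.

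Given $R\subseteq X$, let $d(v)$ be the first link offered to~$v$ by a vertex of~$R$, or $\infty$ if there is none. For $u\in V$, put
\[
E_u:=\{uv\in E'\mid uv\prec d(v)\},
\]
and let $q_u$ be the number of links in~$E_u$ that $u$ offers. These are the first $q_u$ links of~$E_u$.

Put each vertex of~$X$ into~$R$ independently with probability~$1/L$. The offers to a fixed~$v$ come from distinct vertices, so the $i$-th of them precedes~$d(v)$ with probability $(1-1/L)^i$. Hence $\sum_uq_u$ has expectation at most~$nL$. By Markov's inequality, some~$R$ satisfies
\[
|R|\le6c/L\qquad\text{and}\qquad\sum_uq_u\le3nL.
\]
Fix this~$R$. The set $Q:=\{u\mid q_u>\nu L^2\}$ has size at most $3c/L$.

The algorithm guesses $R$, $Q$, and the values of~$p$ on $R\cup Q$. This determines $d$ and all~$E_u$. It keeps
\begin{enumerate}[(a)]
\item all links $d(v)\ne\infty$,
\item for each $u\notin Q$, the first $\lfloor\nu L^2\rfloor$ links of~$E_u$ (all, if there are fewer),
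\item for each $u\in Q$, the links of~$E_u$ that $u$ offers, and
\item at most $6c/L$ further links, which it also guesses.
\end{enumerate}
There are at most $\binom{2c\Delta}{\le6c/L}^3=2^{O((c/L)\log(\Delta L))}$ guesses. The intended ones keep at most $n+n\nu L^2+3nL+6c/L\le11c\nu^2L^2$ links. Larger outputs are discarded.

Let $P\supseteq T$ be the set of links offered by both endpoints. Each connector in~$P$ costs at most $\cost(T)$ and is thus optimal. Let $P_0$ consist of the links of~$P$ kept in (a)--(c), and consider $uv\in P\setminus P_0$. Since $u$ offers it and it was not kept, $uv\notin E_u$. Thus $d(v)\preceq uv\preceq p(v)$, so both endpoints offer~$d(v)$, and $d(v)\in P_0$. Therefore $P_0$ joins~$v$ to a vertex of~$R$, and by symmetry the same holds for~$u$.

It follows that the links in $P\setminus P_0$ touch at most $|R|$ components of $(V,E_\ell\cup P_0)$. As $(V,E_\ell\cup P)$ is connected, at most $|R|$ of these links suffice to restore connectivity. They are a valid choice in~(d).
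\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
Start with all links and the least $\Delta\ge n^2$ of the form~$2^{2^i}$. While $\Delta>(11\nu/\delta)^9$, apply Lemma~\ref{lem:round} with $L=\Delta^{1/8}$ to each current set. Since $11\nu^2\Delta^{1/4}\le\sqrt\Delta$, we may then replace $\Delta$ by~$\sqrt\Delta$. One iteration multiplies the number of sets by $2^{O(c\Delta^{-1/9})}$. Read from the last iteration backwards, the values $\Delta^{-1/9}$ sum to at most $\delta+\delta^2+\delta^4+\dots\le2\delta$.
\end{proof}

\subsection{From connectors to tilings}\label{sec:tilings}

\begin{definition}[piece, tiling]
A \emph{piece} is a nonempty set of links. A \emph{tiling} is a set of pairwise disjoint pieces whose union is a connector. For $t\ge1$, a \emph{$t$-sparse family} is a set~$\cC$ of at most~$ct$ pieces with at most~$t$ links each, together with weights $\omega\colon\cC\to\N$. The weight of $Y\subseteq\cC$ is $\omega(Y):=\sum_{J\in Y}\omega(J)$.
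\end{definition}

\begin{proposition}\label{prop:tilings}
For each $0<\delta\le1/2$ there is a constant $a=a(\delta)$ with the following property. In $2^{O(\delta\log(1/\delta)c)}|I|^{O(1)}$ time, one can list $2^{O(\delta\log(1/\delta)c)}$ families that are $(2\nu)^a$-sparse. At least one of them contains a tiling and is such that the union of each of its lightest tilings is an optimal connector. The constants in the exponents are absolute, and all piece weights are at most~$nW$.
\end{proposition}

Here and in Section~\ref{sec:count}, we use the following vectors. Contract the components of~$G_\ell$, orient the links arbitrarily, and delete one row of the signed incidence matrix. Let $b_e\in\{0,\pm1\}^{c-1}$ be the column of link~$e$. It has at most two nonzero entries. Any $c-1$ columns have determinant~$\pm1$ if their links form a connector, and determinant zero otherwise.

\begin{proof}
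Apply Proposition~\ref{prop:sparse} and process each listed set~$E'$. For the analysis, let $E'$ contain an optimal connector~$T$. Put $\Delta:=(11\nu/\delta)^9$ and $s:=\lceil\delta^{-1}\log\Delta\rceil$. For fixed~$\delta$ we have $s\in O(\log c)$. Hence $s\le\delta c$, and there are only $2^{O(\log^2c)}$ pieces $J\subseteq E'$ with $|J|\le s$. We consider only these pieces.

\emph{Step 1: making the cost additive.}
The graph $(V,T)$ is a forest. Root its trees and scan the vertices bottom-up. If at least~$s$ unmarked edges lie below the current vertex, put it into a set~$B$ and mark these edges. Then $|B|\le c/s$.

Group the links of~$T$ into classes by the transitive closure of sharing a vertex outside~$B$. A class consists of the edges that were unmarked below some vertex outside~$B$ when it was scanned, plus possibly the edge to its parent, or it is a single edge. So each class has at most~$s$ links, and the classes form a tiling~$Y_T$.

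Let $\beta(v):=\inc(v,T)$ for $v\in B$, and $\beta(v):=0$ otherwise. The algorithm guesses~$\beta$ by naming at most $c/s$ pairs $(v,e)$. There are at most $(2e\Delta s)^{c/s}=2^{O(\delta c)}$ possibilities. It then sets
\[
\omega(J):=\sum_{v\in V}\max\{0,\inc(v,J)-\beta(v)\}.
\]
Every tiling~$Y$ satisfies $\cost(\bigcup Y)\le\sum_v\beta(v)+\omega(Y)$. For the right guess, $Y_T$ attains equality, because each vertex outside~$B$ meets at most one of its pieces. For this guess, every lightest tiling therefore gives an optimal connector.

\emph{Step 2: canonical sets.}
Number the pieces. Order the sets~$Y$ of pieces by~$\omega(Y)$, breaking ties by the sum of $2^i$ over the numbers~$i$ of the pieces in~$Y$. Let $b(Y)$ be the exterior product, in any fixed order, of the vectors~$b_e$ over all $J\in Y$ and $e\in J$. Its degree is $\sum_{J\in Y}|J|$. The set~$Y$ is a tiling exactly if $b(Y)$ is nonzero and has degree $c-1$.

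Call~$Y$ \emph{canonical} if $b(Y)$ is not in the rational span of the $b(Y')$ with $Y'<Y$. The first tiling~$Y^*$ in the order is canonical and lightest.

Subsets of canonical sets are canonical. Indeed, let $Z\subseteq Y$ and suppose that $b(Z)$ is a combination of products $b(Z')$ with $Z'<Z$. Multiply by $b(Y\setminus Z)$. The terms in which $Z'$ meets $Y\setminus Z$ vanish. Each other term is a multiple of $b(Z'\cup(Y\setminus Z))$, and $Z'\cup(Y\setminus Z)<Y$. So $Y$ is not canonical.

Let $j:=\lceil\delta c/s\rceil$ and $\theta:=(3/\delta)^s$, so that $\delta c\le js\le2\delta c$. The products of canonical sets are linearly independent. The number of canonical sets of degree at most~$js$ is therefore at most
\[
\binom{c}{\le js}\le(e/\delta)^{js}<\theta^j\le(3/\delta)^{2\delta c}.
\]
We compute these sets by increasing degree. Each nonempty one arises by adding a piece to a canonical set of smaller degree. We sort these candidates and select them greedily by Gaussian elimination. This is correct because the earlier canonical sets span the same space as all earlier sets. It takes $2^{O(\delta\log(1/\delta)c)}|I|^{O(1)}$ time.

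\emph{Step 3: containers.}
This step is a variant of~\cite[Lemma~3.1]{KKN}. Let $\cS$ be the collection of canonical sets with at most~$j$ pieces, so $|\cS|<\theta^j$. Let $\mu(Z)$ count the members of~$\cS$ containing~$Z$. For each $Z\in\cS$, output
\[
\cC_Z:=\{J\mid\mu(Z\cup\{J\})\ge\mu(Z)/\theta\}.
\]
Since $\sum_J\mu(Z\cup\{J\})\le j\mu(Z)$, we have $|\cC_Z|\le j\theta\le c\theta$. Moreover, $s\le\theta\le(2\nu)^a$ for some~$a$ depending only on~$\delta$. So $\cC_Z$ is $(2\nu)^a$-sparse.

It remains to show that some~$\cC_Z$ contains~$Y^*$. Start with $Z=\emptyset$, and while $Y^*\not\subseteq\cC_Z$, add a piece of $Y^*\setminus\cC_Z$ to~$Z$. This maintains $\mu(Z)<\theta^{j-|Z|}$. As $Z\subseteq Y^*$ is canonical, $\mu(Z)\ge1$ whenever $|Z|\le j$. Hence the process stops at some $Z\in\cS$ with $|Z|<j$.
\end{proof}

\subsection{Counting tilings in sparse families}\label{sec:count}

Let $K$ be the power of two with $c^{1/3}\le K<2c^{1/3}$. We split a given family~$\cC$ into \emph{blocks} $\cC_1,\dots,\cC_K$ whose sizes differ by at most one. Part~(i) of Theorem~\ref{thm:main} needs the next result only for $r=1$.

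\begin{proposition}\label{prop:count}
For all $\eps>0$ and integers $r\ge1$ there is an $\eta>0$ with the following property. Let $\cC$ be $c^\eta$-sparse, and let $g_1,\dots,g_K$ be tables of $\lambda$-bit integers. Then
\begin{equation}\label{eq:count}
\sum_{\text{tilings }Y_1,\dots,Y_r\subseteq\cC}\ \prod_{y=1}^Kg_y(Y_1\cap\cC_y,\dots,Y_r\cap\cC_y)
\end{equation}
is computable deterministically in $2^{\eps c}\lambda^{O(1)}$ time.
\end{proposition}

We derive this from a statement on determinants, for which we need one preparatory lemma. Suppose that each row and each column of a matrix is placed at a point of $\{0,1\}^D$. The matrix is \emph{$h$-local} if the row and the column of each nonzero entry are at Hamming distance at most~$h$. Let $P_v$ be the $2^D\times2^D$ permutation matrix of the map $x\mapsto x\oplus v$.

\begin{lemma}[cf.~\cite{AW,OAI}]\label{lem:flip}
For $v\in\{0,1\}^D$ and $1\le h\le D$, one can compute in $2^{O(D)}$ time an $h$-local rational matrix~$P'_v$ such that $P_v-P'_v$ has rank at most $2e^{-h^2/(2D)}\cdot2^D$.
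\end{lemma}

\begin{proof}
Let $X_i$ be the matrix flipping bit~$i$, and let $\Sigma:=\sum_{i:\,v_i=1}(\Id-X_i)/2$. The vectors $((-1)^{\langle u,x\rangle})_x$ for $u\in\{0,1\}^D$ form a common eigenbasis of $\Sigma$ and~$P_v$. Their eigenvalues are the integer $j=\langle u,v\rangle$ and $(-1)^j$, respectively.

Interpolate a polynomial~$p$ of degree at most~$h$ with $p(j)=(-1)^j$ for all integers~$j$ within $h/2$ of $|v|/2$, where $|v|$ is the Hamming weight. Then $P'_v:=p(\Sigma)$ is $h$-local. The difference $P_v-P'_v$ annihilates each basis vector whose~$j$ lies in this interval. By Hoeffding's inequality, the other vectors form a fraction of at most $2e^{-h^2/(2D)}$.
\end{proof}

\begin{lemma}\label{lem:det}
For each $\eps>0$ there is an $\eta>0$ with the following property. Let $A$ be a $\{0,\pm1\}$-matrix with $N$~rows, and let $N^{1/4}\le K=2^D\le N^{1/2}$. Suppose that the columns form $K$~consecutive groups~$C_y$, each with at most $N^{1+\eta}/K$ columns and at most that many nonzero entries. Let $f_y\colon2^{C_y}\to\Z$ be tables of $\lambda$-bit integers that vanish on sets of odd size. Then
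\[
Z:=\sum_{|S|=N}\det(A_S)\prod_yf_y(S\cap C_y)
\]
is computable deterministically in $2^{\eps N}\lambda^{O(1)}$ time. Here $A_S$ is the submatrix with column set~$S$.
\end{lemma}

\begin{proof}
Let $\alpha>0$ be a small rational constant, and assume that $N$ is large. Put
\[
d:=\lceil\log(1/\alpha)\rceil,\qquad h:=\frac{\alpha D}{2d},\qquad\eta:=\frac{\alpha^2}{128d^2},\qquad Q:=N^\eta.
\]
Since $e^D\ge N^{1/4}$, we have $e^{-h^2/(2D)}\le Q^{-4}$. Index the groups by $y\in\{0,1\}^D$, and place the columns of~$C_y$ at~$y$.

\emph{Step 1: placing the rows.}
At most $N/Q$ rows have more than $Q^2$ nonzero entries. Obtain~$A'$ from~$A$ by setting these rows to zero. The \emph{load} of a pair $(x,y)$ is the number of nonzero entries of~$A'$ in rows at~$x$ and columns at~$y$.

We place the rows one at a time. A point~$x$ is forbidden if it already holds at least $2N/K$ rows. It is also forbidden if $(x,y)$ has load at least $4Q^3N/K^2$ for some group~$C_y$ in which the current row of~$A'$ is nonzero. The first rule excludes at most $K/2$ points. The second excludes at most $K/(4Q^2)$ points for each of at most $Q^2$ groups. So some point is allowed, and we use it. In the end, each point holds at most $3N/K$ rows. As $K^2\le N$, each load is at most $\mu:=5Q^3N/K^2$.

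\emph{Step 2: a local matrix plus a matrix of low rank.}
Number the nonzero entries belonging to each pair $(x,y)$. For $v\in\{0,1\}^D$ and $1\le i\le\mu$, define matrices $B_{v,i}$ and~$B'_{v,i}$ as follows. Whenever the pair $(x,x\oplus v)$ has an $i$-th entry, say in row~$k$ and column~$j$, set
\[
B_{v,i}[k,x]:=A'[k,j]\qquad\text{and}\qquad B'_{v,i}[x\oplus v,j]:=1.
\]
All other entries are zero. Then $A'=\sum_{v,i}B_{v,i}P_vB'_{v,i}$. Both outer factors are $0$-local, so
\[
L:=\sum_{v,i}B_{v,i}P'_vB'_{v,i}
\]
is $h$-local. By Lemma~\ref{lem:flip}, the rank~$\rho$ of $A-L$ satisfies
\[
\rho\le N/Q+K\mu\cdot2Q^{-4}K=11N/Q\le\alpha N.
\]
In polynomial time, write $A=L+UU'$ with rational matrices, where $U$ has $\rho$~columns.

\emph{Step 3: marking the flipped bits.}
Obtain $L(z)$ by multiplying each entry of~$L$ by all variables~$z_i$ such that the points of its row and column differ in bit~$i$. Define $Z(z)$ like~$Z$, with $L(z)+UU'$ in place of~$A$. Then $Z=Z(1,\dots,1)$, so it suffices to find all coefficients of~$Z(z)$. This polynomial has total degree at most~$hN$, and degree at most~$N$ in each variable. It thus has at most $(N+1)^D=2^{o(N)}$ monomials.

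Fix $\lfloor D/d\rfloor\ge D/(2d)$ disjoint sets $H\subseteq[D]$ of size~$d$. For each monomial of~$Z(z)$, there is one such~$H$ for which its degree in $\{z_i\mid i\in H\}$ is at most $hN\cdot2d/D=\alpha N$. Hence it suffices to compute~$Z(z)$, for each~$H$, modulo the monomials whose degree in these variables exceeds~$\alpha N$. We fix~$H$ and work in this quotient ring.

\emph{Step 4: dynamic programming.}
Let $\hat a_j$ be the vector of length $N+\rho$ obtained by stacking the $j$-th columns of $L(z)$ and~$U'$. In the exterior algebra, put
\[
F_y:=\sum_{S\subseteq C_y}f_y(S)\bigwedge_{j\in S}\hat a_j\qquad\text{and}\qquad F:=\bigwedge_yF_y.
\]
The~$F_y$ commute because they only have terms of even degree. Write $F[T]$ for the coefficient of the basis element indexed by $T\subseteq[N+\rho]$. The Cauchy--Binet formula gives
\begin{equation}\label{eq:cb}
Z(z)=\sum_{|T|=N}F[T]\cdot\det(\Id\mid U)_T.
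\end{equation}

A \emph{cell} is a maximal set of points that agree on the bits in~$H$. It holds at most $3N/2^d\le3\alpha N$ rows. We multiply the~$F_y$ cell by cell. To multiply by~$F_y$, we run through its $2^{|C_y|}=2^{o(N)}$ sets~$S$ and multiply by their vectors one at a time.

Consider a fully expanded term that contributes to~\eqref{eq:cb}. It selects $N$~columns and picks a distinct coordinate of~$[N+\rho]$ for each. At most $\rho$~rows are never picked. Whenever a column picks a row in another cell, the term gains a factor~$z_i$ with $i\in H$. If the term is nonzero in the quotient ring, this happens at most $\alpha N$ times. At every moment, the set of coordinates picked so far therefore has size at most~$N$ and
\begin{itemize}
\item contains at most $\alpha N$ rows of later cells, and
\item misses at most $\alpha N+\rho\le2\alpha N$ rows of earlier cells.
\end{itemize}
Discarding the coefficients of all other sets after each multiplication does not change~\eqref{eq:cb}. The number of sets retained is at most
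\[
\binom N{\le\alpha N}\binom N{\le2\alpha N}\,2^{3\alpha N}\,2^{\rho}=2^{O(\alpha\log(1/\alpha)N)}.
\]
The matrix entries have a common denominator of polynomial length, so all numbers have $(N\lambda)^{O(1)}$ bits. For sufficiently small~$\alpha$, the total time is $2^{\eps N}\lambda^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Take $N:=2r(c-1)$ rows, divided into $2r$~bands of $c-1$ rows. For each $i\in[r]$, $J\in\cC_y$, and $e\in J$, put two consecutive columns into~$C_y$. The first equals~$b_e$ in band $2i-1$, the second equals~$b_e$ in band~$2i$, and both are zero elsewhere.

A tuple $(Y_1,\dots,Y_r)$ of subsets of~$\cC$ determines the set~$S$ of all columns belonging to pairs $(i,J)$ with $J\in Y_i$. Let $f_y$ agree with~$g_y$ on the subsets of~$C_y$ that arise in this way, and let it be zero on all others.

If $|S|=N$ and $\det(A_S)\ne0$, then every band receives exactly $c-1$ columns. In that case, sort the pairs of columns by~$i$, which does not change the sign. Then separate the two bands of each~$i$, which multiplies the determinant by $\sigma:=(-1)^{r\binom{c-1}2}$. The result is block diagonal, with two equal blocks for each~$i$. So $\det(A_S)=\sigma$ if all~$Y_i$ are tilings, and $\det(A_S)=0$ otherwise. Thus \eqref{eq:count} equals~$\sigma Z$.

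Each group has $O(c^{1+2\eta}/K)$ columns and nonzero entries, and $N^{1/4}\le K\le N^{1/2}$ for large~$c$. Apply Lemma~\ref{lem:det} with $\eps/(2r)$, and let $\eta$ be a third of the constant that it provides.
\end{proof}

\subsection{Handling arbitrary weights}\label{sec:weights}

\begin{proposition}\label{prop:weights}
For all constants $t\ge1$ and $\eps>0$, one can find a lightest tiling of a $t$-sparse family, if a tiling exists, with probability at least~$1/2$. The running time is $2^{\eps c}$ times a polynomial in the input length.
\end{proposition}

Let $\cX\subseteq\{0,1\}^{\cC}$ be the set of incidence vectors of tilings, and let $M:=\lceil ct\rceil\ge|\cC|$. Extend~$\omega$ linearly to~$\Z^{\cC}$. The idea is as follows. If a sum~$v$ of several members of~$\cX$ has nearly minimum weight, then so has every summand in every such decomposition of~$v$. Being a summand of~$v$ can be tested without looking at the weights.

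A theorem of Frank and Tardos~\cite{FT} computes from~$\omega$, in polynomial time, an integer vector with entries of $O(M^3)$ bits whose inner product with each $x\in\{0,\pm1\}^{\cC}$ has the same sign as~$\omega(x)$. We replace~$\omega$ by this vector, which preserves the lightest tilings.

A \emph{blockwise condition} on $(x_1,\dots,x_r)\in\cX^r$ lists, for each block~$\cC_y$, the allowed restrictions of the tuple to that block. Such lists have size~$2^{o(c)}$ for constant~$r$. A set of vectors is \emph{definable} if it is given as the set of values of a fixed sum of some of the~$x_i$, taken over all tuples that satisfy a blockwise condition. The number~$r$ will be bounded by a constant throughout.

Proposition~\ref{prop:count}, with tables of zeros and ones, tests a definable set for emptiness. We call this a \emph{query}. It takes $O(2^{\zeta c})$ time for any constant $\zeta>0$ of our choice. Fixing a coordinate of the sum is a blockwise condition. By backtracking, we can therefore list a definable set with polynomially many queries per element.

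\begin{lemma}\label{lem:sample}
Let $k$ be a constant, let $S\subseteq\{0,\dots,k\}^{\cC}$ be definable, and let $\Gamma,\Theta\ge1$ be given. There is a randomized procedure, using $2^{o(c)}\Theta$ queries and further steps, with the following property. Whenever
\[
\emptyset\ne S'\subseteq S'':=\{v\in S\mid\omega(v)\le\tau\},\qquad|S''|\le\Gamma|S'|,\qquad|S|\le\Theta|S'|
\]
for some $\tau$ and~$S'$, it outputs a member of~$S'$ with probability at least $2^{-o(c)}/\Gamma$. It needs to know neither $\tau$ nor~$S'$.
\end{lemma}

\begin{proof}
View~$S'$ as the leaves of a prefix tree of depth~$K$, with one level per block. At most $q:=\lfloor M\log(k+1)\rfloor+1$ intervals $[d,2d)$, with $d$ a power of two, cover all possible numbers of children. For $y=K,\dots,1$, classify the nodes at depth $y-1$ by this interval. Keep the class with the most leaves below it, say the one for~$d_y$, and delete the leaves below the other classes. In the prefix tree of the remaining leaves, each node at depth $y-1$ has between $d_y$ and~$2d_y$ children. At least $|S'|/q^K$ leaves remain, so $\prod_yd_y\ge|S'|/(2q)^K$.

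The procedure guesses $d_1,\dots,d_K$ at random. It keeps each possible value of block~$y$ independently with probability~$1/d_y$. A vector \emph{survives} if all its blocks are kept, so the survivors in~$S$ form a definable set. Let $\xi:=4(4q)^K=2^{o(c)}$. The procedure lists these survivors, giving up if there are none or more than~$\xi\Theta$. It outputs a uniformly random one among the $\lfloor\xi\Gamma\rfloor$ lightest, or among all if there are fewer.

The guess is right with probability~$q^{-K}$; assume that it is. Walking down the prefix tree, we find a kept child with probability at least $1-(1-1/d_y)^{d_y}\ge1/2$ at each level. So some member of~$S'$ survives with probability at least~$2^{-K}$. The expected numbers of survivors in $S$ and~$S''$ are at most $(2q)^K\Theta$ and $(2q)^K\Gamma$. By Markov's inequality, they exceed $\xi\Theta$ and $\xi\Gamma$ with probability at most $2^{-K-2}$ each. The success probability is therefore at least $q^{-K}2^{-K-1}/(\xi\Gamma)$.
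\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
For a large integer constant~$u$, put
\[
g:=u^3,\qquad k:=(u+1)g,\qquad\Lambda:=(k+1)^{M/u},\qquad\Gamma:=(k+1)^{M/g},\qquad Q:=(2k+1)M.
\]
A \emph{trial} starts with $X:=\cX$ and performs $u^2+1$ rounds of the following steps. It stops early if sampling fails or $X$ becomes empty.
\begin{enumerate}
\item Guess $j\in\{2,\dots,k\}$, and obtain $v\in jX$ by Lemma~\ref{lem:sample} with $\Gamma$ and $\Theta=\Lambda^2$.
\item Keep only those $x\in X$ with $v-x\in(j-1)\cX$.
\item Guess a scale $\pi=2^p$ with $p\in\Z$ and $|p|\in O(M^3)$, and let $\omega':=\lfloor\omega/\pi\rfloor$ entrywise. Guess a residue modulo~$Q$ for each block. Keep only those $x\in X$ whose $\omega'$-weight in each block has the guessed residue.
\item Find a member of~$X$ and record it.
\end{enumerate}
All guesses are uniformly random, and they have only $2^{o(c)}$ possible outcomes. Step~2 adds at most $k-1$ vectors to the tuple defining~$X$, and steps 2 and~3 impose blockwise conditions. So $X$ and~$jX$ remain definable with bounded~$r$.

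Fix a lightest $x^*\in\cX$, and consider a round that starts with $x^*\in X$. Let $S_i:=i(X-x^*)$ for $i\in[k]$. As $0\in X-x^*$, these sets increase with~$i$. Their members have nonnegative weight, and $1\le|S_i|\le(k+1)^M$. By telescoping, some $i\in\{g,2g,\dots,ug\}$ satisfies $|S_{i+g}|\le\Lambda|S_i|$.

Write $S_j^\tau$ for the set of members of~$S_j$ of weight at most~$\tau$. Let $\tau$ be the least integer with $|S_i^\tau|\ge|S_i|/\Lambda$. Telescoping again gives a~$j$ with $i<j\le i+g$ and $|S_j^\tau|\le\Gamma|S_{j-1}^\tau|$. Moreover,
\[
|S_j|\le\Lambda|S_i|\le\Lambda^2|S_i^\tau|\le\Lambda^2|S_{j-1}^\tau|.
\]
Since $jX=jx^*+S_j$, Lemma~\ref{lem:sample} shows that step~1 returns some $v\in jx^*+S_{j-1}^\tau$ with probability at least $2^{-o(c)}/\Gamma$. In that case $v-x^*\in(j-1)X$, so step~2 keeps~$x^*$. Every~$x$ that it keeps satisfies
\begin{equation}\label{eq:excess}
0\le\omega(x-x^*)\le\omega(v)-j\,\omega(x^*)\le\tau.
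\end{equation}

Call the round \emph{good} if, in addition, step~3 guesses the residues of~$x^*$ and, in case $\tau>0$, the scale with $\tau/(2kM)<\pi\le\tau/(kM)$. A round is good with probability at least $2^{-o(c)}/\Gamma$, and a good round keeps~$x^*$. If $\tau=0$, then it records a lightest tiling by~\eqref{eq:excess}.

Suppose that a good round has $\tau>0$, and let $x$ remain after it. Rounding gives
\[
|\omega(x-x^*)/\pi-\omega'(x-x^*)|<M.
\]
With~\eqref{eq:excess}, this yields $|\omega'(x-x^*)|<Q$. The residues thus force $\omega'(x-x^*)=0$, and so $\omega(x-x^*)<M\pi\le\tau/k$. Hence all members of the new set~$S_i$ have weight less than~$\tau$. By the choice of~$\tau$, the set~$S_i$ has shrunk by a factor greater than~$\Lambda$. No other set~$S_{i'}$ has grown.

The product $|S_g||S_{2g}|\cdots|S_{ug}|$ starts at no more than~$\Lambda^{u^2}$, and it is at least one while $x^*\in X$. So if all $u^2+1$ rounds are good, one of them has $\tau=0$. A trial therefore records a lightest tiling with probability at least $2^{-o(c)}\Gamma^{-u^2-1}\ge2^{-o(c)}\Lambda^{-2}$.

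We run $2^{o(c)}\Lambda^2$ trials and return the lightest recorded tiling. Each trial uses $2^{o(c)}\Lambda^2$ queries, which we answer in $O(\Lambda)$ time each. The total time is $2^{o(c)}\Lambda^5$. Since $\log(k+1)/u$ tends to zero as $u$ grows, this is $O(2^{\eps c})$ for a suitable~$u$.
\end{proof}

\subsection{Correctness and running time}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps':=\log(1+\eps)/2$. Choose~$\delta$ so small that both exponential factors in Proposition~\ref{prop:tilings} are at most~$2^{\eps'c}$, and let $a=a(\delta)$. We search each listed family for a lightest tiling and take the cheapest of the resulting connectors, or any connector if none is found. By Proposition~\ref{prop:tilings} and Lemma~\ref{lem:connector}, this gives an optimal solution if the search succeeds in one particular family.

(i) Take~$\eta$ from Proposition~\ref{prop:count} for $\eps'$ and $r=1$, and let $\gamma:=\min\{1,\eta/(2a)\}$. If $\nu\le c^\gamma$ and $c$ is large, then $(2\nu)^a\le c^\eta$. For a listed family~$\cC$, evaluate~\eqref{eq:count} with $g_y(Y):=B^{\omega(Y)}$, where $B:=2^{|\cC|+1}$. These numbers have $(nW)^{O(1)}$ bits. The base-$B$ digits of the result count the tilings of each weight, which reveals the minimum weight. Deleting pieces one at a time, whenever this preserves the minimum, leaves a lightest tiling. The total time is $2^{2\eps'c}(nW)^{O(1)}=(1+\eps)^c(nW)^{O(1)}$.

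(ii) All listed families are $t$-sparse for the constant $t=(2\nu_0)^a$. Applying Proposition~\ref{prop:weights} with~$\eps'$ to each of them takes $(1+\eps)^c|I|^{O(1)}$ time in total. The search in the relevant family succeeds with probability at least~$1/2$.
\end{proof}

\section{Conclusion}

Measured by the number of vertices, \mpsc{} admits every base greater than one, on all graphs and for all weights. Measured by the number~$c$ of obligatory components, the same holds for $n\le c^{1+\gamma}$ and polynomially bounded weights. The constants in Section~\ref{sec:main} are very large, and we do not expect these algorithms to be practical.

We did not succeed in removing the restriction on~$n$. The reduction used in~\cite{BBNNS} turns a \textsc{Set Cover} instance $(U,\mathcal F)$ into an \mpsc{} instance with $c=|U|+1$, $n=|U|+|\mathcal F|+1$, and weights one and two. A $(2-\eps)^cn^{O(1)}$-time algorithm for all instances would thus beat base two for \textsc{Set Cover} with sets of arbitrary size. The results of~\cite{KKN,CMZ} achieve this only for sets of at most logarithmic size.

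Two further questions concern large weights. Can Theorem~\ref{thm:main}(ii) be derandomized or extended to $n\le c^{1+\gamma}$? Can the bound in Theorem~\ref{thm:general} be lowered to $2^cn^{O(1)}$?

\end{document}
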